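# The sharp dimension of the singular set for minimizers of unstable free boundary problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study minimizers, with or without a volume constraint, for equations $-\Delta u=f(u)$ in $\mathbb R^n$, where $f$ jumps upward at $0$. We prove that the singular set $\{u=|\nabla u|=0\}$ has Hausdorff dimension at most $n-3$, and that this bound is optimal. The result covers the unstable obstacle problem, optimal composite membranes, and the least energy nodal solutions of Parini and Weth for $-\Delta u=\operatorname{sgn}u$. We also construct singular optimal membranes and singular least energy nodal solutions.

## 1. Introduction

Let $f=g+\lambda\chi_{(0,\infty)}$, with $g$ Lipschitz and $\lambda>0$. Put $a=g(0)$ and $F(t)=\int_0^tf$. In a domain $\Omega\subset\mathbb R^n$ consider
$$-\Delta u=f(u),\qquad J(u)=\int\tfrac12|\nabla u|^2-F(u),\qquad \Sigma(u)=\{u=0,\ \nabla u=0\}.$$

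A function $u\in H^1_{loc}\cap L^\infty_{loc}$ is a *minimizer* if $J(u)\le J(v)$ whenever $v-u\in H^1\cap L^\infty$ has compact support, the integrals being taken over that support. It is a *constrained minimizer* if it solves the equation, both $\{u>0\}$ and $\{u\le0\}$ have positive measure, and $J(u)\le J(v)$ for all such $v$ with $\int(\chi_{v>0}-\chi_{u>0})=0$.

There are three main examples.

**(N)** Least energy nodal solutions of $-\Delta u=\operatorname{sgn}u$ with Neumann boundary conditions. Parini and Weth [PW, Theorem 1.2] showed that they are the minimizers of $J$ among functions having $0$ as a median, and that their zero sets are null. Hence they are constrained minimizers, with $g=-1$ and $\lambda=2$.

**(O)** Minimizers for the unstable obstacle problem $-\Delta u=\chi_{u>0}$.

**(M)** The composite membrane problem: minimize the first Dirichlet eigenvalue $\Lambda$ of $-\Delta+\alpha\chi_D$ over sets $D\subset\Omega$ of given volume in $(0,|\Omega|)$. An optimal set has the form $D=\{u\le t\}$, where $u>0$ is its eigenfunction and $t>0$ [CGIKO, Theorem 1]. Then $u-t$ is a constrained minimizer for $f(s)=(\Lambda-\alpha\chi_{s\le0})(s+t)$. Indeed, under the constraint, $2J(v-t)$ differs by a constant from $\int|\nabla v|^2+(\alpha\chi_{v\le t}-\Lambda)v^2\ge0$.

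In these examples the free boundary is known to be analytic outside $\Sigma$. The central regularity question is the size of $\Sigma$.

### Previous results

For (N), after the unique continuation theorem of Soave and Weth [SW], Soave and Terracini [ST] proved $\dim\Sigma\le n-2$ for all nontrivial solutions.

For (O), Monneau and Weiss [MW] proved that minimizers have $\Sigma=\emptyset$ in the plane and $\dim\Sigma\le n-2$ in general. Their argument for full regularity when $n\ge3$ had a gap, noted in [CKT]. Andersson, Shahgholian and Weiss then constructed a stable singular solution in $\mathbb R^3$ and analysed singularities of codimension two [ASW1, ASW2].

For (M), partial regularity is due to Shahgholian [S] and Chanillo and Kenig [CK]. Full regularity in the plane is due to Chanillo, Kenig and To [CKT].

Recently, Ferreri, Mazari-Fouquer and Prunier [FMP] treated a wide class of related control problems. They obtained planar regularity and, without the volume constraint, the bound $n-2$. To my knowledge, no bound below $n-2$ was known for any of these problems when $n\ge3$.

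### New results

**Theorem A.** *Let $n\ge3$, and let $u$ be a minimizer or a constrained minimizer. Then $\dim_H\Sigma(u)\le n-3$. In particular, this holds for* (N), (O) *and* (M).

Let $Q=2z_3^2-z_1^2-z_2^2$. We say that $u$ has a *conical singularity* at $0$ if $u(rz)/(r^2|\log r|)$ converges in $C^1(B_1)$ to a positive multiple of $Q$ as $r\to0$. In that case $u\notin C^{1,1}$, and the free boundary is tangent to the cone $\{Q=0\}$.

**Theorem B.**

*(a) For every $f$ and every $n\ge3$ there is a minimizer with a conical singularity and $\dim\Sigma=n-3$.*

*(b) There is a bounded analytic domain in $\mathbb R^3$ such that, for every small $\alpha>0$ and a suitable volume,* (M) *has a unique optimal set, and $u-t$ has a conical singularity.*

*(c) For every $n\ge3$ there is a bounded Lipschitz domain in which* (N) *has a unique least energy nodal solution up to sign. This solution has a conical singularity and $\dim\Sigma=n-3$.*

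Part (a) is a short complement to the stable example of [ASW1]. We do not prove that $\mathcal H^{n-3}(\Sigma)$ is locally finite.

### Strategy

Federer's dimension reduction alone does not give Theorem A. At some singular points $r^{-2}u(r\,\cdot)\approx Mx_1x_2$ with $M\to\infty$. After normalization, the nonlinearity disappears in the limit, and the instability of the cross $\{x_1x_2=0\}$ is no longer visible.

We therefore subtract an exact planar solution and blow up the remainder, in the spirit of Figalli and Serra [FS]. The key is a threshold of size $\sqrt M e^{-\pi\sqrt M}$. Stability prevents the remainder from being much smaller than this. Far above it, the remainder is almost harmonic. At the threshold, the remainder satisfies a new almost monotonicity formula. Together these facts force almost homogeneity at most scales, and a covering argument in the style of Cheeger and Naber [CN] finishes the proof.

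## 2. Preliminaries

Write $v_r(z)=r^{-2}v(rz)$, $u_{z_0,r}=(u(z_0+\cdot))_r$ and $\mathcal Dv=z\cdot\nabla v-2v$, so that $r\partial_rv_r=\mathcal Dv_r$. "Homogeneous" means homogeneous of degree two. The norm $\|\cdot\|$ is that of $L^2(B_1)$. Let $\mathbb H$ be the space of harmonic quadratic forms, with norm $|P|=\|P\|/\|z_1z_2\|$.

**Lemma 1.** *Let $u$ be as in Theorem A. For $z_0$ in a compact subset of $\Sigma$ and small $r$, the function $\tilde u=u_{z_0,r}$ satisfies, with $\omega=Cr$,*
$$|\Delta\tilde u+a+\lambda\chi_{\tilde u>0}|\le\omega\quad\text{in }B_1,\tag{E}$$
$$\lambda\int(|\phi|-|\tilde u|)^+\le\int|\nabla\phi|^2+\omega\quad\text{for }\phi\in H^1_0(B_1),\ |\phi|\le1.\tag{S}$$

*Proof.* For a minimizer, one-sided variations give $g(u)+\lambda\chi_{u\ge0}\le-\Delta u\le g(u)+\lambda\chi_{u>0}$. So the equation holds in both cases, and (E) follows.

If $\phi$ is supported in $B_r(z_0)$ and $|\phi|\le r^2$, then
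$$J(u+\phi)+J(u-\phi)-2J(u)=\int|\nabla\phi|^2-\lambda\int(|\phi|-|u|)^++O(r^{n+4}).$$
This gives (S) for minimizers.

In the constrained case, choose a smooth compactly supported vector field $\xi$, vanishing near $z_0$, with $\int_{u>0}\operatorname{div}\xi=1$. Since $u$ solves the equation, flowing along $\xi$ for time $t$ changes $J$ by $O(t^2)$. It changes the volume by $t+O(t^2)$. We can thus restore the constraint at cost $O(r^{2n})$, so $J(u\pm\phi)\ge J(u)-Cr^{2n}$. Divide by $r^{n+2}$ and use $n\ge3$. ∎

Call a $C^1$ function *almost stable* if it satisfies the conclusion of Lemma 1. We shall prove Theorem A for all almost stable functions.

Following [ASW1], let $P(z_0,r)$ be the projection of $u_{z_0,r}$ on $\mathbb H$, taken here in $L^2(\partial B_1)$. Since $\Delta u$ is bounded, $\nabla^2u$ is locally in BMO. As $u$ and $\nabla u$ vanish at $z_0$, this gives, locally uniformly in $z_0\in\Sigma$,
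$$\|u_{z_0,r}-P(z_0,r)\|_{C^{1,1/2}(B_R)}\le C_R,\qquad|r\partial_rP|\le C,\qquad|P|\le C\log\tfrac1r.\tag{1}$$
The second bound follows from the first because $\mathcal DP=0$. We also use Green's identity in the form
$$r\frac d{dr}\int_{\partial B_1}v_rH=\int_{B_1}H\,\Delta v_r\qquad(H\in\mathbb H).\tag{2}$$

Let $\Sigma_\infty$ be the set of $z_0\in\Sigma$ at which $|P(z_0,r)|\to\infty$ as $r\to0$.

**Lemma 2** (cf. [MW]). *If $z_0\in\Sigma\setminus\Sigma_\infty$, then $u_{z_0,r}$ is bounded in $C^{1,1/2}_{loc}$ as $r\to0$, and its limits are homogeneous.*

*Proof.* Take $z_0=0$. Weiss's energy
$$\mathcal W(r)=\int_{B_1}\big(\tfrac12|\nabla u_r|^2-au_r-\lambda u_r^+\big)-\int_{\partial B_1}u_r^2$$
satisfies $r\mathcal W'=\int_{\partial B_1}(\mathcal Du_r)^2+O(r)$. Its quadratic part is unchanged when $P=P(0,r)$ is subtracted from $u_r$. So $\mathcal W(r)=-\lambda\int_{B_1}P^++O(1)$ by (1). If $\mathcal W(0+)=-\infty$, then $|P|\to\infty$. Otherwise $P$ is bounded and $\int_0\int_{\partial B_1}(\mathcal Du_r)^2\,\frac{dr}r<\infty$. ∎

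## 3. Symmetric singular solutions

### 3.1. Construction

In $\mathbb R^3$ let $Q$ be as above, and in $\mathbb R^2$ let $Q=z_1z_2$. "Symmetric" means invariant under all orthogonal maps preserving $Q$. Symmetric $C^1$ functions have zero gradient at $0$, and symmetric elements of $\mathbb H$ are multiples of $Q$.

**Lemma 3.** *There is $\delta_0>0$ with the following property. Let $D\ni0$ be a bounded Lipschitz domain in $\mathbb R^2$ or $\mathbb R^3$. Let $\psi\in C^2(\overline D)$ have $0$ as its only critical zero in $\overline D$, with $|\nabla^2\psi(0)-\nabla^2Q|<\delta_0$. Let $w=w_A$ satisfy $w/A\to\psi$ in $C^1(\overline D)$ as $A\to\infty$.*

*Suppose that in a fixed ball about $0$ we have $w=A\psi_A+\varphi_A$, where both terms are symmetric and vanish at $0$, $\psi_A\to\psi$ in $C^2$, $\varphi_A$ is uniformly bounded, and*
$$-\Delta\varphi_A=b_1+b_2\vartheta,\qquad\chi_{w>0}\le\vartheta\le\chi_{w\ge0}.$$
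*Here $b_1,b_2$ are uniformly bounded in $C^{0,1}$ and $b_2(0)\ge c>0$. Define $m(r)$ by letting $(m(r)-A)Q$ be the projection of $(\varphi_A)_r$ on $\mathbb H$. Then, for large $A$:*

*(i) $\Sigma(w)=\{0\}$, and hence $\vartheta=\chi_{w>0}$ a.e. As $r\to0$, we have $w_r=m(r)Q+O(1)$ in $C^1(B_1)$ and $-rm'(r)\to c_0>0$.*

*(ii) In dimension three, $\int_D(|\phi|-|w|)^+\le CA^{-1}\|\phi\|^2_{H^1(D)}$ for all $\phi\in H^1(D)$.*

*Proof.* Fix a small $r_0$, independent of $A$. Applying (1) to $\varphi_A$ gives $m(r_0)=A+O(1)$ and
$$\|w_r-m(r)Q\|_{C^1(B_1)}\le C\delta_0A\qquad(r\le r_0)$$
for large $A$, with $C$ absolute. As long as $m(r)\ge A/2$, we therefore have $\vartheta(r\,\cdot)=\chi_{Q>0}$ outside $\{|Q|\le 2C\delta_0\}$. By (2),
$$-rm'(r)\int_{\partial B_1}Q^2=b_2(0)\int_{B_1}Q\,\vartheta(r\,\cdot)+O(r)\ge c'>0.$$
Thus $m\ge A/2$ on $(0,r_0]$ and $m\to\infty$. Hence $\vartheta(r\,\cdot)\to\chi_{Q>0}$ a.e., and $-rm'$ converges. Also $\nabla w\cdot\nabla Q\ge cA|z|^2$ in $B_{r_0}$. Outside $B_{r_0}$, the $C^1$ convergence excludes singular points. This proves (i).

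For (ii), combine $\nabla Q/|z|^2$ and $\nabla\psi$ with nonnegative cutoffs. This gives a fixed field $\xi$ with $|\xi|\le C/|z|$ and $|\operatorname{div}\xi|\le C/|z|^2$, such that $\xi\cdot\nabla w\ge0$ in $D$ and $\xi\cdot\nabla w\ge cA$ on a fixed neighbourhood $E$ of $\{\psi=0\}$.

The function $G=\int_0^w(|\phi|-|t|)^+dt$ satisfies $|G|\le\phi^2$ and $\nabla G=(|\phi|-|w|)^+\nabla w+O(|\phi||\nabla\phi|)$. The divergence theorem for $G\xi$, followed by the Hardy and trace inequalities, gives
$$cA\int_E(|\phi|-|w|)^+\le C\int_D\Big(\frac{|\phi||\nabla\phi|}{|z|}+\frac{\phi^2}{|z|^2}\Big)+C\int_{\partial D}\phi^2\le C\|\phi\|_{H^1}^2.$$
Outside $E$ we have $|w|\ge cA$, so $(|\phi|-|w|)^+\le C\phi^2/A$. ∎

As in Andersson and Weiss [AW], we produce symmetric solutions by a fixed point argument. Suppose that $\vartheta\mapsto w[\vartheta]$ sends symmetric functions $D\to[0,1]$ to symmetric functions, and is continuous from the weak-* topology to $C(\overline D)$. Then
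$$\chi_{w[\vartheta]>0}\le\vartheta\le\chi_{w[\vartheta]\ge0}\quad\text{for some }\vartheta.\tag{3}$$
To see this, apply Schauder's theorem to $\vartheta\mapsto\min\{1,k\,w[\vartheta]^+\}$ and let $k\to\infty$.

**Proof of Theorem B(a).** Let $D=B_1$ and $w[\vartheta]=AQ+\varphi$, where $-\Delta\varphi=g(w/A)+\lambda\vartheta$, $\varphi$ is constant on $\partial B_1$, and $\varphi(0)=0$. For large $A$, the contraction principle gives a unique such $\varphi$, bounded in $C^1$. By (3) and Lemma 3 we obtain a solution of
$$-\Delta w=g(w/A)+\lambda\chi_{w>0}.\tag{4}$$

In dimension three, adding $\phi\in H^1_0(B_1)$ to $w$ increases the energy of (4) by at least
$$\tfrac12\int|\nabla\phi|^2-\frac CA\int\phi^2-\lambda\int(|\phi|-|w|)^+\ge0.$$
So $A^{-1}w(\sqrt A\,z)$ minimizes $J$ in a ball and has a conical singularity. Integrating over slices shows that it remains a minimizer when $n-3$ dummy variables are added. ∎

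### 3.2. Crosses

Until the end of Section 5, we normalize $\lambda=\pi/2$ by multiplying $u$ by a constant. Write $z=(x,y)\in\mathbb R^2\times\mathbb R^{n-2}$, $\tau=|x|$ and $p=x_1x_2$. The *axis* is $\{x=0\}$. A bar denotes the average over rotations of $x$.

Fix a planar solution $U^\circ$ of (4) with $g\equiv a$, constructed as above, and let $m$ be its function from Lemma 3. Fix $\ell_0$ small. A *cross of strength $M=m(\ell)$* is a function $U(z)=U^\circ_\ell(x)$ with $\ell\le\ell_0$, in some orthonormal coordinates. Every large strength occurs, and $U_r$ is a cross for $r\le1$.

For $\tau\le1$ put $M(\tau)=m(\ell\tau)$. Then
$$M\le M(\tau)\le M+C\log\tfrac1\tau,\qquad|\nabla^jU-M(\tau)\nabla^jp|\le C\tau^{2-j}\quad(j=0,1,2).\tag{5}$$
The cases $j=0,1$ are (1). They show that $\{U_\tau>0\}$ has uniformly $C^{1,1/2}$ boundary in $\{\frac12<|x|<2\}$. The Newtonian potential of a $C^{1,1/2}$ domain has bounded second derivatives [BC], and this gives $j=2$.

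On the circle of radius $\tau$, the function $U/(M(\tau)\tau^2)$ is $O(1/M)$-close in $C^1$ to $\frac12\sin2\theta$, which has four zeros with slopes $\pm1$. Since $4\lambda=2\pi$, the nondecreasing function $\mu_\tau(\xi)=\lambda\,\overline{(\chi_{U>-\xi}-\chi_{U>0})}$ satisfies
$$|\mu_\tau(\xi)-q|\le C|q|\big(M^{-1}+|q|\big),\qquad|\mu_\tau(\xi)|\le C\min\{1,|q|\},\qquad q=\frac{\xi}{M(\tau)\tau^2}.\tag{6}$$

By (5), $|\mathcal DU|\le C\tau^2$ and $|\nabla\mathcal DU|\le C\tau$. So the vector field $Y=z-(\mathcal DU)\nabla U/|\nabla U|^2$ satisfies
$$Y\cdot\nabla U=2U,\qquad\|Y-z\|_{C^{0,1}(B_1)}\le C/M.\tag{7}$$

Let $\mathcal P=\{P\in\mathbb H:\bar P=0\}$. It is spanned by $x_1x_2$, $x_1^2-x_2^2$ and the products $x_iy_j$.

**Lemma 4.** *Let $U_k$ be crosses in fixed coordinates, with strengths $M_k\to\infty$. Let $\varepsilon_k>0$ be bounded.*

*(i) For each $P\in\mathcal P$ there are crosses $U_k'$ with $(U_k'-U_k)/\varepsilon_k\to P$ uniformly in $B_1$.*

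*(ii) Suppose that $U_k'$ are crosses, $|b_k|\le\frac14$, and $(U_k'(\cdot-b_k)-U_k)/\varepsilon_k$ is bounded in $L^2(B_{1/2})$. Then a subsequence converges uniformly in $B_1$ to an element of $\mathcal P+\operatorname{span}(x_1,x_2)$. The limit lies in $\mathcal P$ if $b_k=0$.*

*Proof.* The functions $\mathcal DU^\circ_\ell$ are locally uniformly Hölder, symmetric and $O(|x|^2)$. Their Laplacians $-\lambda x\cdot\nabla\chi_{U^\circ_\ell>0}$ tend to zero in distributions as $\ell\to0$. So every limit is a multiple of $p$, and projecting on $\mathbb H$ gives $\mathcal DU_\ell^\circ\to-c_0p$.

Let $\xi$ range over the span of the infinitesimal translations in $x$ and the infinitesimal rotations of the $(x_1,x_2)$- and $(x_i,y_j)$-planes. Put
$$\Phi_k(t,\xi)=(U_k)_{e^{-t}}\circ\exp(\xi/M_k).$$
The differential of $\Phi_k$, as a map into $C(\overline B_1)$, converges uniformly on bounded sets to $(t,\xi)\mapsto c_0tp+\xi\cdot\nabla p$. This is an isomorphism onto $\mathcal P+\operatorname{span}(x_1,x_2)$, and $\mathcal P$ corresponds to the parameters with no translation. This proves (i).

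In (ii), we have $M_k'\,p\circ R_k-M_kp=O(1)$, where $R_k$ is the rigid motion defining $U_k'(\cdot-b_k)$. Hence $M_k'=M_k+O(1)$. Moreover, $R_k$ is $O(1/M_k)$-close to the identity modulo motions preserving $p$, and these also preserve $U_k$. So $U_k'(\cdot-b_k)=\Phi_k(t_k,\xi_k)$ with bounded parameters. The convergence of the differentials now gives $(t_k,\xi_k)=O(\varepsilon_k)$, and (ii) follows. ∎

## 4. Solutions near a cross

In this section $U$ is a cross of strength $M$, and $u\in C^1(\overline B_1)$ satisfies (E) and (S) with $\omega\le e^{-7\sqrt M}$. All statements hold for $M$ large in terms of the fixed parameters. Put
$$w=u-U,\qquad h=\lambda(\chi_{u>0}-\chi_{U>0}),$$
so that $|\Delta w+h|\le\omega$. Define
$$\rho_*=e^{-\frac\pi2\sqrt M},\qquad s_*=M\rho_*^2,\qquad\varepsilon_*=\varepsilon_*(M)=\sqrt M\rho_*^2 .$$

### 4.1. The threshold

**Lemma 5.** $\sup_{B_{1/2}}|w|\ge cs_*$.

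*Proof.* Suppose that $|w|\le s=M\rho^2$ in $B_{1/2}$, where $\rho=e^{-L}\rho_*$ and $L$ is a large constant. Let $|y|\le\frac18$ and $4\rho\le\tau\le\frac18$. Interior estimates give $|\nabla w|\le C(s/\tau+\tau)$, so (5) gives
$$|\nabla u|\le M\tau\,(1+CM^{-1/2}+C\rho^2/\tau^2).$$
On each such circle, $u$ crosses the interval $[-s,s]$ at least four times. Hence, for $0\le\xi\le s$,
$$\lambda\int_{\text{circle}}(\xi-|u|)^+\,d\mathcal H^1\ge\frac{4\lambda\xi^2}{\max|\nabla u|}\ge\frac{2\pi\xi^2}{M\tau}\big(1-CM^{-1/2}-C\rho^2/\tau^2\big).$$

Put $t=\log\frac1{8\tau}$ and $T=\log\frac1{32\rho}$. Let $\varphi=\sin\frac{\pi t}{2T}$ for $0\le t\le T$, extended by $0$ for $t<0$ and by $1$ for $t>T$. Note that $\int\varphi^2dx\le C/M$. Apply (S) to $s\zeta(y)\varphi$, where $\zeta$ is a fixed cutoff in $\{|y|<\frac18\}$. After division by $2\pi s^2\int\zeta^2$, we obtain
$$\frac1M\Big(\frac T2-C\Big)\le\frac{\pi^2}{8T}+\frac CM+\frac{C\omega}{s^2}.$$
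Since $M\omega/s^2\to0$, it follows that $T-\pi^2M/(4T)\le C$, with $C$ independent of $L$. But $T=\frac\pi2\sqrt M+L-\log32$. This is a contradiction for large $L$. ∎

**Lemma 6.** *Let $\frac12\le R<R'\le1$. Suppose that $|w|\le s=M\rho^2$ in $B_{R'}$, with $\rho_*\le\rho\le\frac12$. Put $e=\|w\|+s/\sqrt M$. Then, with $C$ depending on $R$ and $R'$,*
$$\overline{|h|}\le C\min\{1,\rho^2/\tau^2\}\ \text{ in }B_{R'},\qquad\int_{B_{R'}}|h|\le\frac{Cs}{\sqrt M},$$
$$|w-\bar w|\le Ce\quad\text{and}\quad|w|\le Ce\log\frac4{\tau+\rho}\quad\text{in }B_R.$$

*Proof.* We have $|h|\le\lambda(\chi_{U>-s}-\chi_{U>s})$. The first line follows from (6) and $\log(1/\rho)\le\frac\pi2\sqrt M$.

Let $\Gamma(|x|,y)$ be the Newtonian kernel and $\Pi=\Gamma*(h\chi_{B_{R'}})$. Then $\|\Pi\|_{L^1(B_1)}\le Ce$, so $|w-\Pi|\le Ce$ in $B_R$. It remains to estimate $\Pi$.

As $z$ moves on the circle $(\tau,y)$, the oscillation of $\Gamma(z-z')$ is at most
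$$\Gamma(|\tau-\tau'|,y-y')-\Gamma(\tau+\tau',y-y').$$
This does not depend on the angle of $x'$, and its integral in $y'$ is $\frac1{2\pi}\log\frac{\tau+\tau'}{|\tau-\tau'|}$. Hence
$$|\Pi-\bar\Pi|\le C\rho^2\int_0^\infty\log\frac{\tau+\tau'}{|\tau-\tau'|}\,\frac{d\tau'}{\tau'}\le C\rho^2 .$$
Integrating first in $y'$ and then in the angle also gives
$$|\bar\Pi|\le C\int_0^1\log\frac4{\max\{\tau,\tau'\}}\min\Big\{1,\frac{\rho^2}{\tau'^2}\Big\}\tau'd\tau'\le C\rho^2\sqrt M\log\frac4{\tau+\rho}.\qquad∎$$

The next lemma uses only (E), (6) and $M(\tau)\ge M$. It therefore also applies, with the same $M$, after zooming in at any point of the axis.

**Lemma 7.** *For all $\theta\in(0,1)$ and $\Lambda\ge1$ there is $K$ with the following property. If $|w|\le s$ in $B_1$, $\|w\|\le\Lambda s/\sqrt M$ and $s\ge Ks_*$, then $|w(x,0)|\le\theta s$ for $|x|\le\frac12$.*

*Proof.* Write $s=M\rho^2$ and $K=e^{6L}$, where $L\ge1$ is chosen below. If $\rho>\frac12$, the elementary bound $|w|\le C\|w\|+C$ in $B_{1/2}$ suffices. So assume $e^{3L}\rho_*\le\rho\le\frac12$.

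Put $t=-\frac12\log(\tau^2+\rho^2)$. Then
$$|\nabla t|^2=\frac{\tau^2}{(\tau^2+\rho^2)^2},\qquad-\Delta t=\frac{2\rho^2}{(\tau^2+\rho^2)^2}.$$
We work in $\{\tau\le\frac12,\ |y|\le\frac12\}$, where $t\ge0$. By Lemma 6, $V=\bar w+Ce$ satisfies $w\le V$. Hence $-\Delta V\le\mu_\tau(\min\{s,V^+\})+\omega$.

Put $k^2=(1+C/M)/M$, with $C$ from (6). Use (6) for $\tau\ge\rho$, the bound $\mu_\tau\le\lambda$ for $\tau\le\rho$, and Lemma 6. We get
$$-\Delta V\le k^2|\nabla t|^2V^++C_1\rho^2(-\Delta t)+\omega,\qquad V\le C_2\Lambda ks(1+t).\tag{8}$$

Take $C_2\ge1$ and set $A=16C_2\Lambda$, $B=4nA$ and $\tau_0=\theta/(4B)$. On $Z=\{\tau<\tau_0,\ |y|<\frac12\}$ consider
$$\Phi=s(\theta+A|y|^2)\,\varphi(t)-BLks\,\tau,\qquad\varphi(t)=\sin k(t+L).$$
Since $t\le\frac\pi2\sqrt M-3L$, we have $k(t+L)\le\frac\pi2-kL$. Therefore
$$\tfrac12k(t+L)\le\varphi\le k(t+L)\le2kL/\tau,\qquad\varphi'\ge\tfrac12k^2L .$$
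It follows that $\Phi\ge\frac14ks(\theta+A|y|^2)(t+L)>0$ on $\overline Z$. Since $\Delta\tau=1/\tau$, it also follows that
$$-\Delta\Phi\ge k^2|\nabla t|^2\Phi+\tfrac12\theta L\rho^2(-\Delta t)+ks .$$

Choose $L$ so large that $\theta L\ge2C_1$ and $\theta L\ge4C_2\Lambda(1+\log\frac1{\tau_0})$. Then $V\le\Phi$ on $\partial Z$. Since $\omega\le ks$, we also have $-\Delta(V-\Phi)\le k^2|\nabla t|^2(V-\Phi)^+$ in $Z$.

The operator $-\Delta-k^2|\nabla t|^2$ has the strictly positive supersolution $\Phi$, so it satisfies the maximum principle. Hence $V\le\Phi$, and $w(x,0)\le\theta s$ for $\tau\le\tau_0$. For $\tau\ge\tau_0$, the second bound in (8) suffices because $k\to0$. The argument for $-w$ is identical. ∎

**Proposition 8.** *We have $\|w\|\ge c\varepsilon_*$. For $R<1$ and $\delta>0$,*
$$\sup_{B_R}|w|\le\sqrt M\big(\delta\|w\|+C_{\delta,R}\,\varepsilon_*\big).\tag{9}$$
*In particular, $\sup_{B_R}|w|\le C_R\sqrt M\|w\|$.*

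*Proof.* Let $S=\max(1-|z|)^{n/2}|w(z)|$ be attained at $z^*=(x^*,y^*)$. Fix $\kappa\le\frac14$ and $\Lambda\ge1$, and let $K(\Lambda)$ be given by Lemma 7 with $\theta=2^{-n}$. We claim that
$$S\le\sqrt M\big(\kappa^{-n/2}\Lambda^{-1}\|w\|+\kappa^2K(\Lambda)\,\varepsilon_*\big).\tag{10}$$
Put $d=\kappa(1-|z^*|)$. In $B_{2d}(z^*)$ we have $|w|\le s:=2^{n/2}|w(z^*)|$.

Suppose that $|x^*|\le d/2$. After rescaling $B_d((0,y^*))$ to $B_1$, the conclusion of Lemma 7 fails at $z^*$. So either $d^{-n/2}\|w\|>\Lambda s/\sqrt M$ or $s/d^2<Ks_*$. Each alternative implies (10).

Suppose that $|x^*|>d/2$. Use Green's representation in $B_{d/4}(z^*)$, and estimate the kernel and $h$ as in Lemma 6. This gives
$$|w(z^*)|\le Cd^{-n/2}\|w\|+C\omega+\frac{Cs}M\int_{|\tau'-|x^*||<d/4}\log\frac d{|\tau'-|x^*||}\,\frac{d\tau'}{\tau'}.$$
The last term is at most $Cs/M$ and can be absorbed. So $S\le C\kappa^{-n/2}\|w\|+C\omega$, which implies (10) for large $M$.

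Taking $\Lambda=1$ and $\kappa$ small in (10), and using Lemma 5, gives $\|w\|\ge c\varepsilon_*$. Taking $\kappa=\frac14$ and $\Lambda$ large gives (9). ∎

### 4.2. A monotonicity formula for the remainder

Fix a radially nonincreasing $\zeta\in C_c^\infty(B_{1/2})$ with $\zeta=1$ on $B_{1/8}$. Define $\beta\ge0$ by $\nabla\zeta=-\beta z$. Put
$$\Psi=uh=\lambda\int_0^w(\chi_{U>-\xi}-\chi_{U>0})\,d\xi,\qquad W(r)=\int\big(\tfrac12|\nabla w_r|^2-\Psi_r\big)\zeta-\int w_r^2\beta .$$

**Lemma 9.** *Suppose that $\|w\|$ stays bounded as $M\to\infty$. Then $|W(1)|\le C\|w\|^2$, and for fixed $r<\frac18$,*
$$c\int_{B_{1/8}\setminus B_r}\frac{(\mathcal Dw)^2}{|z|^{n+4}}\le W(1)-W(r)+o(\|w\|^2).$$

*Proof.* By Proposition 8, Lemma 6 applies with $R=\frac12$, $R'=\frac34$ and $s=M\rho^2=C\sqrt M\|w\|$. Since $0\le\Psi\le wh$, Caccioppoli's inequality gives
$$\int_{B_{1/2}}|\nabla w|^2+\Psi\le C\sqrt M\|w\|^2.\tag{11}$$

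*The bound on $W(1)$.* This requires a cancellation between the two terms in (11). Integration by parts gives
$$W(1)=\int(\tfrac12wh-\Psi)\zeta+O(\|w\|^2).$$
The region $\tau\le\rho$ contributes $O(s\rho^2)=O(\|w\|^2)$. On a circle with $\tau\ge\rho$, put
$$\nu=\frac1{M(\tau)\tau^2},\qquad\gamma=\frac s{M\tau^2}\Big(M^{-1/2}+\frac{\rho^2}{\tau^2}\Big).$$
Since $|w-\bar w|\le Cs/\sqrt M$, the average $\bar h$ lies between the values $\mu_\tau(\bar w\pm Cs/\sqrt M)$. Thus (6) gives
$$\bar h=\nu\bar w+O(\gamma),\qquad\overline{wh}=\nu\bar w^2+O(s\gamma),$$
$$\bar\Psi=\int_0^{\bar w}\mu_\tau+O(s\gamma)=\tfrac12\nu\bar w^2+O(s\gamma).$$
The leading terms cancel, and $\int_\rho^1s\gamma\,\tau\,d\tau\le Cs^2/M\le C\|w\|^2$.

*Monotonicity.* By (7), $Y\cdot\nabla\chi_{U>0}=0$ in distributions. Since $\Psi=\lambda(u^+-u\chi_{U>0})$, we get $Y\cdot\nabla\Psi=h\,Y\cdot\nabla u$. Equivalently,
$$h\,(Y\cdot\nabla w-2w)=Y\cdot\nabla\Psi-2\Psi .$$
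Test the equation for $w$ with $\zeta\,(Y\cdot\nabla w-2w)$, integrate by parts, and then replace $Y$ by $z$. By (7) and (11), the total error is at most
$$CM^{-1/2}\|w\|^2+C\omega M^{1/4}\|w\|=o(\|w\|^2).$$
The result is
$$\int\beta\,(\mathcal Dw+2w)\,\mathcal Dw=-\int\big(\tfrac12|\nabla w|^2-\Psi\big)\big((n+2)\zeta+z\cdot\nabla\zeta\big)+o(\|w\|^2).$$
The main term on the right is the derivative at $1$ of the first integral in $W$. The same computation at scale $t$ therefore gives
$$tW'(t)=\int\beta(\mathcal Dw_t)^2+o(\|w\|^2),$$
uniformly for $r\le t\le1$. Integrate in $t$. ∎

## 5. Proof of Theorem A

Let $u$ be almost stable. In §§5.1–5.3, all centres lie in a fixed compact subset of $\Sigma$.

### 5.1. The second blow-up

Choose a cross $U^{z_0,r}$ nearest to $u_{z_0,r}$ in $L^2(B_1)$, and put
$$\varepsilon(z_0,r)=\|u_{z_0,r}-U^{z_0,r}\|,\qquad v^{z_0,r}=\frac{u_{z_0,r}-U^{z_0,r}}{\varepsilon(z_0,r)},\qquad\sigma(z_0,r)=\frac{\varepsilon(z_0,r)}{\varepsilon_*(|P(z_0,r)|)}.$$
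Let $\mathcal Q\subset\mathbb H$ be the set of forms of rank at most two. By (1), (5) and scaling,
$$\varepsilon=\operatorname{dist}(P,\mathcal Q)+O(1),\qquad\varepsilon(z_0,r/2)\le\min\{\varepsilon(z_0,r)+C,\ C\varepsilon(z_0,r)\},\tag{12}$$
where the distance is taken in $L^2(B_1)$.

**Proposition 10.** *Suppose that $|P(z_k,r_k)|\to\infty$ and that $\varepsilon_k=\varepsilon(z_k,r_k)$ is bounded. Then $\sigma_k=\sigma(z_k,r_k)\ge c$ for large $k$. After rotations and passage to a subsequence, $v^{z_k,r_k}\to v$ weakly in $L^2(B_1)$ and strongly in $L^2_{loc}(B_1)$. Moreover:*

*(i) $|v|\le C\log(4/\tau)$ in $B_{1/2}$, $v$ is harmonic off the axis, and $v-\bar v$ is harmonic in $B_1$.*

*(ii) $v\perp\mathcal P$ in $L^2(B_r)$ for every $r\le1$.*

*(iii) For $r<1$, $\varepsilon(z_k,rr_k)\,v^{z_k,rr_k}/\varepsilon_k\to v_r$ in $L^2(B_1)$. Both $\varepsilon(z_k,rr_k)/\varepsilon_k$ and $\sigma(z_k,rr_k)/\sigma_k$ tend to $\|v_r\|$.*

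*(iv) If $\sigma_k\to\infty$, then $v$ is harmonic in $B_1$.*

*(v) $\int_{B_{1/8}\setminus B_r}|z|^{-n-4}(\mathcal Dv)^2\le C(1+\|v_r\|^2)$ for $r<\frac18$.*

*Proof.* The strength of $U_k=U^{z_k,r_k}$ is $M_k=|P(z_k,r_k)|+O(1)\le C\log(1/r_k)$. So $\omega=Cr_k\le e^{-7\sqrt{M_k}}$, and Section 4 applies. It also applies after any fixed rescaling. Bounded changes of $M$ change $\varepsilon_*$ by a factor $1+o(1)$, so Proposition 8 gives $\sigma_k\ge c$.

Apply Lemma 6 with $s=C_R\sqrt{M_k}\,\varepsilon_k$. Locally, $\Delta v^{z_k,r_k}$ is bounded in $L^1$, and it tends to zero in $L^1$ away from the axis. Also $|v^{z_k,r_k}|\le C_R\log(4/\tau)$ in $B_R$. This gives the convergence. The limit $\Delta v$ is a measure on the axis, so it is invariant under rotations of $x$. This proves (i).

If $\sigma_k\to\infty$, then (9) lets us take $s=2\delta\sqrt{M_k}\,\varepsilon_k$ for any $\delta>0$. Hence $\Delta v=0$, which is (iv).

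Optimality of $U_k$ and Lemma 4(i) give $2\int_{B_1}vP\le\|P\|^2$ for all $P\in\mathcal P$. So (ii) holds for $r=1$. It follows for all $r$, because $\bar v\perp\mathcal P$ and $v-\bar v$ is harmonic.

By Lemma 4(ii), every subsequential limit in (iii) has the form $v_r-P$ with $P\in\mathcal P$. Comparison with the cross $(U_k)_r$ gives $\|v_r-P\|\le\|v_r\|$. So $P=0$ by (ii).

Finally, (v) follows from Lemma 9 and lower semicontinuity. Here $|W(r)|\le C\|w_r\|^2$, by the same lemma applied at scale $r$. ∎

### 5.2. Almost all scales are good

Call $(z_0,r)$ *$(K,\eta)$-good* if $|P(z_0,r)|\ge1/\eta$ and at least one of the following holds:

- $\varepsilon(z_0,r)>K$;
- $v^{z_0,r}$ is within $\eta$ of a homogeneous function in $L^2(B_1)$.

**Proposition 11.** *Let $z_0\in\Sigma_\infty$ and $K,\eta>0$. The set of $j\in\mathbb N$ for which $(z_0,2^{-j})$ is $(K,\eta)$-good has density one.*

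*Proof.* Call the other indices *bad*. Write $\varepsilon_j,\sigma_j$ for the values at $(z_0,2^{-j})$, and note that $\sigma_{j+1}/\sigma_j=(1+o(1))\,\varepsilon_{j+1}/\varepsilon_j$.

For harmonic $v\ne0$, the function $E(r)=\|v_r\|$ has the form $E(r)^2=\sum_dc_d^2r^{2d-4}$. Hence
$$E(\tfrac12)^2\le E(1)E(\tfrac14),\tag{13}$$
with equality only if a single degree $d$ occurs.

*Step 1. For each $\kappa\in(0,1)$ there is $N$ such that $j\ge N$ and $\sigma_j\ge N$ imply $\varepsilon_{j+1}\le(1+\kappa)\varepsilon_j$.*

Say that there is growth at $j$ if $\varepsilon_{j+1}>(1+\kappa)\varepsilon_j$. By (12), growth forces $\varepsilon_j\le C/\kappa$.

If $j$ and $\sigma_j$ are large, growth at $j$ implies growth at $j+1$. Otherwise Proposition 10 gives a harmonic limit with
$$E(1)\le1,\qquad E(\tfrac12)\ge1+\kappa,\qquad E(\tfrac14)\le(1+\kappa)E(\tfrac12).$$
This forces equality in (13) and $1+\kappa=2^{2-d}$, which is impossible.

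Growth also increases $\sigma_j$. So once it occurs with $j$ and $\sigma_j$ large, it continues forever. This contradicts $\varepsilon_j\le C/\kappa$.

*Step 2. There are $\theta\in(0,1)$ and $N'$ such that every bad $j\ge N'$ with $\sigma_j\ge N'$ satisfies $\varepsilon_{j+1}\le(1-\theta)\varepsilon_j$.*

Otherwise a sequence of bad indices has a harmonic limit with $E(\frac12)\ge1\ge E(1)$. Step 1 gives $E(\frac14)\le E(\frac12)$. By (13), $E(1)=1$ and $v$ is homogeneous. Since $\|v\|=1$, the convergence is strong in $L^2(B_1)$. This contradicts badness.

*Step 3. For each $\kappa\in(0,1)$ there is $N_2$ such that the bad indices with $\sigma_j\ge N_2$ have upper density at most $4\kappa/\theta$.*

Take $N$ from Step 1. By (12), we can choose $N_1\ge1$ so that, for large $j$, $\sigma_j<N$ implies $\sigma_{j+1}\le N_1$. Put $L_j=\log\max\{\sigma_j,N_1\}\ge0$ and $N_2=\max\{N',3N_1\}$.

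For all large $j$ we have $L_{j+1}-L_j\le2\kappa$. For large bad $j$ with $\sigma_j\ge N_2$ we have $L_{j+1}-L_j\le-\theta/2$. Summing in $j$ proves the claim.

*Step 4. For each $N_2$, the bad indices with $\sigma_j\le N_2$ have density zero.*

Otherwise, for every $I$, there are fixed integers $0=i_0<\dots<i_I$ and a sequence $j_k\to\infty$ such that all the $j_k+i_l$ are such indices. Let $v$ be the limit at the scales $2^{-j_k}$, and put $r_l=2^{-i_l}$.

For $l\ge1$, Proposition 10 gives $c/N_2\le\|v_{r_l}\|\le N_2/c$. It also shows that $V_l=v_{r_l}/\|v_{r_l}\|$ is at distance at least $\eta$ from the homogeneous functions, and that $|V_l|\le C\log(4/\tau)$ in $B_{1/2}$.

Choose $b=b(\eta)\in\mathbb N$ so that $V_l$, and every homogeneous function of norm at most $2$, has norm at most $\eta/4$ on $B_{2^{-b}}$. Poincaré's inequality along rays then gives
$$\int_{B_1\setminus B_{2^{-b}}}|z|^{-n-4}(\mathcal DV_l)^2\ge c(\eta)\qquad(l\ge3).$$
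For $3\le l\le I-b$, the annuli $B_{r_l}\setminus B_{2^{-b}r_l}$ lie in $B_{1/8}\setminus B_{r_I}$ and overlap at most $b$ times. Proposition 10(v) now bounds $I$ in terms of $\eta$ and $N_2$, a contradiction.

Since $\theta$ does not depend on $\kappa$, Steps 3 and 4 finish the proof. ∎

### 5.3. The dimension of $\Sigma_\infty$

**Lemma 12.** *For every $\delta>0$ there are $K,\eta>0$ with the following property. If $G\subset\Sigma$ has diameter at most $r/4$, and $(z,r)$ is $(K,\eta)$-good for all $z\in G$, then $G$ lies within $\delta r$ of an affine $(n-3)$-plane.*

*Proof.* Suppose that $\varepsilon(z_0,r)>K$ for some $z_0\in G$. By (12), the Hessian of $P=P(z_0,r)$ has at least three eigenvalues of modulus at least $cK$. By (1), $|\nabla P|\le C$ on $(G-z_0)/r$. So $K=C/\delta$ settles this case.

If no $\eta$ works in the remaining case, take counterexamples $G_k,r_k$ with $\eta_k\to0$. Choose successively $n-1$ points $z_k^0,\dots,z_k^{n-2}\in G_k$, each at distance at least $\delta r_k$ from the affine span of the preceding ones. Relabel them so that $\varepsilon_k=\varepsilon(z_k^0,r_k)$ is the largest of their values of $\varepsilon$.

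Let $v$ be the limit at $(z_k^0,r_k)$. It is homogeneous and $\|v\|=1$. Along a subsequence, $b_k^i=(z_k^i-z_k^0)/r_k\to b^i$, and the $b^i$ are affinely independent. They lie on the axis, because $|\nabla u_{z^0_k,r_k}-M_k\nabla p|\le C$ in $B_{1/2}$.

On $B_{1/2}$, the translated cross $U^{z_k^i,r_k}(\cdot-b_k^i)$ is within $\varepsilon_k$ of $u_{z_k^0,r_k}$ in $L^2$. Their difference is within $\eta_k\varepsilon_k$ of a function homogeneous about $b_k^i$. By Lemma 4(ii), there are polynomials $P^i$ with $\overline{P^i}=0$ such that $v-P^i$ is homogeneous about $b^i$ in $B_{1/2}$. Averaging gives
$$(z-b^i)\cdot\nabla\bar v=2\bar v\qquad(i=0,\dots,n-2).$$

Hence $\nabla_y\bar v=0$ and $\bar v=c\tau^2$. Since $\bar v$ is harmonic off the axis, $\bar v=0$. Thus $v$ is harmonic and homogeneous, and so $v\in\mathcal P$. This contradicts Proposition 10(ii). ∎

**Proposition 13.** $\dim_H\Sigma_\infty\le n-3$.

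*Proof.* Let $\delta=2^{-l}$, and take $K,\eta$ from Lemma 12. Let $A_N$ be the set of $z$ such that $(z,\delta^i)$ is good for at least $(1-1/l)N$ of the indices $1\le i\le N$. By Proposition 11, each point of $\Sigma_\infty$ in our compact set lies in $A_N$ for all large $N$.

Split $A_N$ into at most $2^N$ classes according to the set of good indices. The part of one class in a ball of radius $\delta^i$ can be covered by $C\delta^{-n}$ balls of radius $\delta^{i+1}$. If $i$ is good for that class, Lemma 12 shows that $C\delta^{3-n}$ balls suffice. Here $C$ depends only on $n$.

So $A_N$ is covered by $C_\delta\,(2C\delta^{3-n-3/l})^N$ balls of radius $\delta^N$. It follows that $\dim_H\Sigma_\infty\le n-3+C'/l$. Let $l\to\infty$. ∎

### 5.4. Conclusion

Every blow-up $u_0$ given by Lemma 2 satisfies (S) with $\omega=0$, for all bounded compactly supported $\phi\in H^1(\mathbb R^n)$. Testing with $t\phi$ and letting $t\to0$ shows that $\{u_0=0\}$ is null. So (E) also passes to the limit, and $u_0$ is almost stable in $\mathbb R^n$.

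Suppose that $\mathcal H^s(\Sigma(u))>0$ for some $s>n-3$. We use Federer's reduction [G, Chapter 11]. By Proposition 13, there is a point of $\Sigma\setminus\Sigma_\infty$ at which $\Sigma$ has positive upper $\mathcal H^s_\infty$-density. By Lemma 2 and $C^1$ convergence, some homogeneous blow-up $u_0$ at this point has $\mathcal H^s(\Sigma(u_0))>0$.

Let $V$ be the space of translations leaving $u_0$ invariant. If $\dim V\le n-3$, we repeat the argument for $u_0$ at a point outside $V\cup\Sigma_\infty(u_0)$. This gains one invariant direction. After finitely many steps we reach a blow-up $u_0=u_0(x)$ depending on at most two variables, with $u_0(0)=0$.

Test (S) with $\varphi(x)\zeta(y/R)$, where $\varphi$ and $\zeta$ are nonnegative and equal to $1$ on the unit balls. Dividing by $R^{n-2}$ and letting $R\to\infty$ gives
$$0<\int_{|x|<1}(1-|u_0|)^+dx\le C\int_{\mathbb R^2}|\nabla\varphi|^2 .$$
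A logarithmic cutoff makes the right side arbitrarily small. This contradiction proves Theorem A. ∎

## 6. Singular global optimizers

Here $Q=2z_3^2-z_1^2-z_2^2$, and "symmetric" has the meaning given in §3.1.

### Proof of Theorem B(b)

Let $j_0,j_2$ be the spherical Bessel functions. Let $R_0\in(\pi,2\pi)$ be the first positive zero of $j_2$. For small $\delta>0$ put
$$\psi_0=15\,j_2(|z|)\,Q(z)/|z|^2+\delta j_0(|z|).$$
Then $-\Delta\psi_0=\psi_0$, $\nabla^2\psi_0(0)=\nabla^2Q+O(\delta)$, and $\psi_0<0$ on $\partial B_{R_0}$. Let $\Omega\Subset B_{R_0}$ be the component of $\{\psi_0>0\}$ containing $0$. Its first Dirichlet eigenfunction is $\psi_0$.

When $\delta=0$, the critical zeros of $\psi_0$ in $\overline B_{R_0}$ are the origin and the two circles $\partial B_{R_0}\cap\{Q=0\}$. For small $\delta$, the only critical point near the origin is the origin itself. Near the circles, the angular derivative vanishes only on $\partial B_{R_0}$. Thus, for a fixed small $\delta$, the boundary $\partial\Omega$ is analytic, and $\psi=\psi_0-\delta$ satisfies the hypotheses of Lemma 3 on $\Omega$.

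For symmetric $\vartheta:\Omega\to[0,1]$, let $(\Lambda,u)$ be the first Dirichlet eigenpair of $-\Delta+\alpha(1-\vartheta)$, normalized by $\int u\psi_0=\int\psi_0^2$. The spectral gap and elliptic estimates give $|\Lambda-1|+\|u-\psi_0\|_{C^1}\le C\alpha$. Moreover,
$$-\Delta\frac{u-\psi_0}\alpha=\Big(\frac{\Lambda u-\psi_0}\alpha-u\Big)+u\vartheta .$$
Apply (3) and Lemma 3 to $w[\vartheta]=(u-u(0))/\alpha$, with $A=1/\alpha$. We obtain a first eigenfunction $u$ for the set $D=\{u\le t\}$, where $t=u(0)$. The function $u-t$ has a conical singularity, and
$$\int_\Omega(|\phi|-|u-t|)^+\le C\|\phi\|_{H^1}^2$$
with $C$ independent of $\alpha$.

Let $|D'|=|D|$. Normalize the positive first eigenfunction for $D'$ as $v=u+\phi$ with $\int u\phi=0$. It is uniformly bounded for small $\alpha$. We have
$$\int|\nabla v|^2+(\alpha\chi_{D'}-\Lambda)v^2=\int\big(|\nabla\phi|^2+(\alpha\chi_D-\Lambda)\phi^2\big)+\alpha\int(\chi_{D'}-\chi_D)(v^2-t^2).$$
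The last integrand is at least $-C(|\phi|-|u-t|)^+$. By the spectral gap, the right side is therefore at least $(c-C\alpha)\|\phi\|_{H^1}^2$. So $D$ is optimal for small $\alpha$. If $D'$ is also optimal, then $\phi=0$, and hence $D'=D$ up to a null set. ∎

### Proof of Theorem B(c)

Fix a smooth, symmetric, star-shaped domain $\mathcal O\subset\mathbb R^3$ that contains $B_1$ and agrees outside $B_2$ with the cone
$$\{|z_3|<\tfrac13|z|\}\cup\{|z_3|>\tfrac23|z|\}.$$
It has an equatorial end, numbered $0$, and two polar ends, numbered $1$ and $2$. Their solid angles are $\frac{4\pi}3,\frac{2\pi}3,\frac{2\pi}3$. Form $\Omega_R$ by truncating the polar ends at radius $R$ and the equatorial end at a radius $R'\in[R/2,2R]$.

*Step 1: the limit $R\to\infty$.* Let $-\Delta u=b$ in $\Omega_R$ with Neumann conditions, where $|b|\le1$ and $u(0)=0$. Suppose that $R^{-3}\int_{\text{end }i}b\to I_i$.

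Each end satisfies $\|u-u_i\|_{L^6}\le C\|\nabla u\|_{L^2}$ uniformly in $R$, where $u_i$ is the mean of $u$ over the end. Together with Poincaré's inequality and elliptic estimates in $\mathcal O\cap B_3$, this gives $\|\nabla u\|_{L^2}+|u_i|\le CR^3$. The local $L^\infty$ estimate at scale $|z|$ then gives $|u-u_i|\le CR^3|z|^{-1/2}$ on end $i$.

Thus a subsequence of $R^{-3}u$ converges, uniformly on $\Omega_R$ and in $C^1$ on bounded sets, to a harmonic function $\psi_I$ with Neumann conditions. This function has a limit $\psi^i$ and an outward flux $I_i$ at end $i$. Its spherical mean on that end is $\psi^i-c_iI_i/|z|$, with $c_i>0$.

If such a function is nonconstant, the maximum principle shows that any end with the smallest limit has negative flux. Hence $\psi_I$ is determined by $I$ and is linear in $I$. By reflection symmetry,
$$R^{-6}\int bu\to\sum_iI_i\psi^i=\gamma_1(I_1^2+I_2^2)+2\gamma_2I_1I_2.\tag{14}$$
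Here $\gamma_1,\gamma_2>0$, because when $I_1>0=I_2$ the smallest limit occurs only at end $0$. We always have $|I_1|,|I_2|\le\nu:=2\pi/9$. So (14) is maximal exactly when $I_1=I_2=\pm\nu$.

*Step 2: the optimal limit has one critical point.* Let $\psi=\psi_I$ with $I_1=I_2=\nu$. It is symmetric. Outside some ball $B_{R_0}$ it satisfies $\psi\ge c$ on the polar ends and $\psi\le-c$ on the equatorial end.

With $\tau=|(z_1,z_2)|$, define the stream function $S$ on the meridian region $\{\tau>0,\ z_3>0\}$ of $\mathcal O$ by
$$S_\tau=2\pi\tau\,\partial_3\psi,\qquad S_{z_3}=-2\pi\tau\,\partial_\tau\psi.$$
It solves $S_{\tau\tau}-S_\tau/\tau+S_{z_3z_3}=0$. It equals $0$ on the axis and on $\{z_3=0\}$, and it equals $\nu$ on $\partial\mathcal O$.

Separation of variables in the ends gives $\nabla\psi=c_iI_iz/|z|^3+o(|z|^{-2})$. So the limit values of $S$ at infinity lie in $[0,\nu]$, and $z\cdot\nabla S\to0$. Hence $0<S<\nu$. By Hopf's lemma, $\nabla\psi\ne0$ on $\partial\mathcal O$ and on $\{z_3=0,\ \tau>0\}$.

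The function $z\cdot\nabla S$ solves the same equation as $S$, and it is nonnegative on the boundary by star-shapedness. So it is positive inside.

Finally, $S/\tau^2$ is harmonic in $\mathbb R^4\times\mathbb R$, when $\tau$ is read as the radius in $\mathbb R^4$. It is odd in $z_3$ and equals $\pi\,\partial_3\psi$ on the axis. The strong maximum principle and Hopf's lemma give $\partial_3\psi>0$ on the positive axis and $\partial_3^2\psi(0)>0$. Thus $0$ is the only critical point of $\psi$, and $\nabla^2\psi(0)=\kappa\nabla^2Q$ with $\kappa>0$.

*Step 3: a singular solution.* Let $D=\mathcal O\cap B_{R_0}$. For symmetric $\vartheta:D\to[0,1]$, put $b=2\vartheta-1$ in $D$ and $b=\operatorname{sgn}\psi$ outside $D$. Choose $R'$ so that $\int_{\Omega_R}b=0$. It depends continuously on $\vartheta$, and $R'/R\to1$.

Let $w[\vartheta]$ be the Neumann solution of $-\Delta w=b$ that vanishes at $0$. In $B_1$ it is the sum of a harmonic function and a bounded potential. By Steps 1 and 2, we may apply (3) and Lemma 3, with $A=\kappa R^3$ and limit $\psi/\kappa$. For large $R$ we obtain a Neumann solution $u$ of $-\Delta u=b=\operatorname{sgn}u$ in $\Omega_R$, with $\Sigma(u)=\{0\}$ and a conical singularity.

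*Step 4: it has least energy.* Regard $u$ as a function on $\Omega=\Omega_R\times(0,1)^{n-3}$, and put $D'=D\times(0,1)^{n-3}$. Let $u'$ be any Neumann solution with $J(u')\le J(u)$, and put $b'=\operatorname{sgn}u'$. Since $J=-\frac12\int|u|$ at solutions, $\int b'u'\ge\int bu$.

The function $u'$ differs by $O(1)$ from its average over the cube. Indeed, on functions with zero cube average, the Neumann heat semigroup of the product decays exponentially in $L^\infty$, uniformly in $R$.

Apply Step 1 and (14) to this average. After a change of sign, $u'-u$ is uniformly within $o(R^3)$ of a constant. Both functions have median zero, so $u'-u=o(R^3)$. Hence $b'=b$ outside $D'$.

Let $\phi=u'-u-c$, with $c$ chosen so that $\phi$ has mean zero on $D'$. Since $\int b'=0$,
$$J(u')-J(u)=\tfrac12\int|\nabla\phi|^2-\int(b'-b)(u+\phi)\ge\tfrac12\int|\nabla\phi|^2-2\int_{D'}(|\phi|-|u|)^+ .$$
By Lemma 3(ii) on slices and Poincaré's inequality in $D'$, the right side is at least $(\frac12-CR^{-3})\int|\nabla\phi|^2$. So for large $R$ the function $\phi$ is constant, and $u'=u$. The singular set of $u$ is $\{0\}\times(0,1)^{n-3}$. ∎
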